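\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cG}{\mathcal G}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\ee}{\mathbf e}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\mld}{\operatorname{mld}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\dv}{\operatorname{div}}

\title[Minimal log discrepancies of exceptional Fano varieties]{Upper and lower
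bounds for the smallest minimal log discrepancy of an exceptional Fano variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give exceptional Fano $n$-folds whose minimal log discrepancy is asymptotic to
$18/(5s_n^2)$, where $s_n$ is Sylvester's sequence. They disprove a conjecture of
Esser, Liu and Wang in every dimension at least $4$. For large $n$, they attain
the exact minimum among nondegenerate hypersurfaces in toric varieties. We also
prove that every exceptional Fano $n$-fold has minimal log discrepancy at least
$s_n^{-C}$, for an absolute constant $C$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

All varieties are complex.

\noindent\textbf{Extremal varieties in high dimensions}. The boundedness theorems
of birational geometry rarely say how large their bounds are. Examples built from
Sylvester's sequence $s_0=2$, $s_{n+1}=s_0\cdots s_n+1$ show that many of these
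bounds must be doubly exponential in the dimension, and they have led to precise
conjectures \cite{ETW,Ess,Tot}.

\noindent\textbf{Minimal log discrepancies of exceptional Fano varieties}. A klt
Fano variety $X$ is \emph{exceptional} if $(X,D)$ is klt for all effective
$D\sim_\Q-K_X$. Such varieties are bounded in each dimension \cite{Bir}, so their
minimal log discrepancies (mlds) have a positive minimum. For surfaces the minimum
is $3/35$, by Liu and Shokurov \cite{LS}. Esser, Liu and Wang \cite{ELW} found
examples of dimension $n$ with mld
\begin{equation}\label{eq:ELW}
\frac{4(s_n-1)}{s_n^3-9s_n}\quad(n\text{ even}),\qquad
\frac{4(s_n-3)}{s_n^3-19s_n+14}\quad(n\text{ odd}),
\end{equation}
which is asymptotic to $4/s_n^2$. They conjectured that these values are the
smallest possible \cite[Conjecture 1.2]{ELW}. We show that they are not.

For $n\ge3$ put $M=s_n-1$ and
\[
(u,v)=\begin{cases}
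\bigl(\frac56M+1,\ \frac23M\bigr)&n\text{ even},\\[2pt]
\bigl(\frac23M-s_{n-1}+1,\ \frac56M+s_{n-1}\bigr)&n\text{ odd},
\end{cases}
\qquad m_n=\frac{2(u-2)}{u^2(v-1)-4v}.
\]

\begin{theorem}\label{thm:A}
For each $n\ge3$ there is an exceptional Fano $n$-fold $X_n$, a well-formed
hypersurface in a weighted projective space, with $\mld(X_n)=m_n$. We have
$m_n\sim 18/(5s_n^2)$, and $m_n$ is smaller than \eqref{eq:ELW} for every $n\ge4$.
\end{theorem}

The threefold $X_3$ is the one in \cite{ELW}. The next result shows that no
further search among general toric hypersurfaces can improve on $X_n$ in large
dimension. The class is made precise in Definition \ref{def:nondeg}. It contains
$X_n$ and the examples of \cite{ELW}.

\begin{theorem}\label{thm:B}
For all sufficiently large $n$, the smallest mld of an exceptional Fano $n$-fold
that is a nondegenerate toric hypersurface is exactly $m_n$.
\end{theorem}

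The third result has no hypothesis on how the variety is presented.

\begin{theorem}\label{thm:C}
There is an absolute constant $C$ such that every exceptional Fano $n$-fold $X$
satisfies $\mld(X)\ge s_n^{-C}$.
\end{theorem}

So the smallest mld in dimension $n$ is $2^{-\Theta(2^n)}$. We expect the following
replacement for the conjecture of \cite{ELW}.

\begin{conjecture}
For $n\ge3$, every exceptional Fano $n$-fold has mld at least $m_n$.
\end{conjecture}

We do not prove this in full. Theorem \ref{thm:B} proves it for nondegenerate toric
hypersurfaces of large dimension, and Theorem \ref{thm:C} proves it up to a fixed
power. We have not computed $C$ or the threshold for $n$ in Theorem \ref{thm:B}.

\noindent\textit{Idea of the proofs}.
\begin{itemize}
\item \textbf{The examples.} The equations in \cite{ELW} put the variables
$x_1,\dots,x_{n-1}$ into one mixed monomial. We divide them between two. The
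resulting variety is birationally a double cover of $\PP^n$, and we read off both
the mld and exceptionality from $n+2$ hyperplanes. The use of the transposed
exponent matrix is in the spirit of Esser \cite{Ess}.
\item \textbf{Optimality.} A small mld yields numbers satisfying product--sum
inequalities of the kind found by Averkov \cite{Ave} for lattice simplices. We
prove a stability version of the resulting Sylvester bound \cite{IK,Sou}. The
primitivity of the rays of a fan then forces a loss of
$2\cdot\frac32\cdot\frac65=\frac{18}5$, and the error terms determine the
extremal configuration.
\item \textbf{The general bound.} We bound the Seshadri constant of a log
canonical divisor by induction, using the successive minima of Ambro and Ito
\cite{AI} on a cone. Induction through lc centers follows the pattern of
Hacon, McKernan and Xu \cite{HMX}. A key step tests a determinant of jets along the
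diagonal of a self-product. Diagonal estimates involving Seshadri constants appear
in recent work on the index of Calabi--Yau varieties (see \cite{UI} and the OpenAI
preprints cited there). We claim no priority for that idea, and we prove the form
we need.
\end{itemize}

\noindent\textit{Sketch of the paper}. Sections \ref{sec:prelim} and \ref{sec:toric}
collect the tools. Sections \ref{sec:examples} and \ref{sec:mld} prove Theorem
\ref{thm:A}. Section \ref{sec:optimal} proves Theorem \ref{thm:B}. Section
\ref{sec:lower}, which does not use Sections \ref{sec:toric}--\ref{sec:optimal},
proves Theorem \ref{thm:C}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
Put $M_k=s_k-1=s_0\cdots s_{k-1}$, so that $\sum_{i<k}1/s_i=1-1/M_k$. We write
$\ee_i$ for unit vectors and $\one=\sum\ee_i$.

The log discrepancy of a divisor $E$ over a pair $(X,D)$ is $a_E(X,D)$, and
$\mld(X)=\inf_Ea_E(X,0)$. In a sub-pair, $D$ may have negative coefficients.
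\emph{Standard} coefficients are those of the form $1-1/r$ with $r\in\Z_{>0}$.
We write $D\preceq D'$ if $D'-D$ is $\Q$-linearly equivalent to an effective
divisor. We use the minimal model program as in \cite{BCHM}.

A point is \emph{very general} if it is generic over a countable algebraically
closed field of definition of the data at hand. A subvariety is \emph{moving} if it
contains such a point. It is then a general member of a covering family. We tacitly
normalize subvarieties when we consider divisors on them.

\subsection{Positivity}
The following results are used only in Section \ref{sec:lower}.

\smallskip\noindent(P1) \emph{Successive minima} \cite{AI}. Let $H$ be an ample
$\Q$-Cartier divisor on a projective $d$-fold $W$, and let $x$ be very general. Let
$\mathrm{Bs}_t$ be the intersection of the supports of all effective $D\sim_\Q H$
with $\mult_xD>t$. Put $\eps_i=\inf\{t:\dim_x\mathrm{Bs}_t\ge i\}$, which reverses
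the indexing of \cite{AI}. Then $\eps=\eps_1$ is the Seshadri constant. The
\emph{width} $w=\eps_d$ is the supremum of $\mult_xD$. We have
\[
\eps_1\cdots\eps_d\le H^d\le d!\,\eps_1\cdots\eps_d.
\]
If $F\ni x$ is a component of $\mathrm{Bs}_t$, then $\mult_FD\ge\mult_xD-t$ for all
effective $D\sim_\Q H$. This is the differentiation lemma of \cite{EKL}; see
\cite[Section 3]{AI}.

\smallskip\noindent(P2) \emph{Subadjunction} \cite[Sections 8.6--8.7]{Kol}. Let
$(W,\Theta)$ be a normal projective pair with $\Theta\ge0$, and let $A$ be ample.
Suppose that near the generic point of $F$, the variety $W$ is smooth, $\Theta$ is
supported on an effective $\Q$-Cartier divisor $\Gamma\le\Theta$ which is ample on
$W$, and the pair is lc with non-klt locus $F$. Then tie-breaking and Kawamata's
subadjunction give $\Theta_F\ge0$ with $K_F+\Theta_F\sim_\Q(K_W+\Theta+A)|_F$.

\smallskip\noindent(P3) \emph{Semipositivity} \cite[Theorem 1.3 and Section 2]{CP}.
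Let $(W,\Delta)$ be a projective log smooth pair with $K_W+\Delta$ pseudo-effective,
and let $\Omega$ be its orbifold cotangent bundle on an adapted cover. Quotients of
$\Omega$ have nonnegative degree on each movable class $\alpha$ from $W$, and
maximal slopes add under tensor products. Hence
$\mu_{\alpha,\max}(\Omega^{\otimes i})\le i(K_W+\Delta)\cdot\alpha$.

\section{Log discrepancies of toric hypersurfaces}\label{sec:toric}

\begin{definition}\label{def:nondeg}
Let $\PP$ be a projective $\Q$-factorial toric variety with torus $T$. Let $f$ be a
Laurent polynomial with Newton polytope $P$, such that the restriction of $f$ to
each face of $P$ (including $P$) defines a smooth subscheme of $T$. If the closure
$X$ of $\{f=0\}$ is a normal variety and $-(K_\PP+X)$ is big, we call $X$ a
\emph{nondegenerate toric hypersurface}.
\end{definition}

The condition on $f$ holds when its coefficients are general. Let $\Lambda$ be the
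cocharacter lattice and $\mathcal V\subset\Lambda$ the set of primitive generators
of the rays of $\PP$. For $p\in\Lambda^\vee_{\mathbb R}$ and $x\in\Lambda$, put
\[
A_p(x)=\langle p,x\rangle-\min_P\langle\,\cdot\,,x\rangle,\qquad
Q=\{p:A_p(x)\le1\text{ for all }x\in\mathcal V\}.
\]
Then $Q$ is the polytope of $-(K_\PP+X)$, so it has full dimension.

\begin{lemma}\label{lem:toric}
If such an $X$ is an exceptional Fano variety with $\mld(X)<1$, then
$Q\subset\operatorname{int}P$, and there is a primitive $\xi\in\Lambda$ with
$\mld(X)\ge\max_{p\in Q}A_p(\xi)$.
\end{lemma}

\begin{proof}
For rational $p\in Q$, the toric divisor $D_p=\sum_{x\in\mathcal V}(1-A_p(x))D_x$ is
effective and $K_\PP+X+D_p\sim_\Q0$. Adjunction gives $B_p\ge0$ on $X$ with
$K_X+B_p\sim_\Q0$. By exceptionality, $(X,B_p)$ is klt.

Take a smooth common refinement of the fan of $\PP$ and the normal fan of $P$. The
strict transform $\tilde X$ is smooth and transverse to the toric strata \cite{Kho}.
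The crepant boundary on it is $\sum(1-A_p(x))D_x|_{\tilde X}$, summed over the rays
of the refinement. The divisor $D_x$ meets $\tilde X$ when $x$ is minimized on a
face of positive dimension. If $p\notin\operatorname{int}P$, some such $x$ has
$A_p(x)\le0$: take a facet normal or a vector orthogonal to $P$. This contradicts
the klt property.

Let $E$ compute $\mld(X)$, and put $\xi=\sum\ord_E(D_x|_{\tilde X})\,x$. The vectors
that occur lie in one cone, so $a_E(X,0)\ge a_E(X,B_p)\ge A_p(\xi)$. If $\xi=0$,
then $a_E(X,B_p)\ge1$, which is excluded. Finally, replace $\xi$ by the primitive
vector on its ray.
\end{proof}

\section{The examples and their well-formedness}\label{sec:examples}

Let $n\ge3$. Partition $\{1,\dots,n-1\}$ as
\[
(I,J)=\begin{cases}(\{2,\dots,n-1\},\{1\})&n\text{ even},\\
(\{1,n-1\},\{2,\dots,n-2\})&n\text{ odd}.\end{cases}
\]
Then $|I|$ is even, $u=M(1-\sum_{I}1/s_i)$ and $v=M(1-\sum_{J}1/s_i)$. Define
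\begin{gather*}
b=\tfrac12u(v-1),\qquad a_{n+1}=N=b+v,\qquad a_n=\tfrac12ub-v,\\
r=a_n+N-1,\qquad d=Mr,\qquad a_i=d/s_i\quad(i<n).
\end{gather*}
Since $M$ and the $M/s_i$ with $1\le i<n$ are $2$ modulo $4$, the number $v$ is even
and $u\equiv2\pmod4$. So $b$ and $a_n$ are odd integers. Let
$X=X_n\subset\PP=\PP(a_0,\dots,a_{n+1})$ be defined by
\begin{equation}\label{eq:X}
x_0^2+x_1^3+\dots+x_{n-1}^{s_{n-1}}
+x_n^{u+2}x_{n+1}^2\prod_{i\in I}x_i+x_nx_{n+1}^b\prod_{i\in J}x_i=0.
\end{equation}
For $n=4$, the last two monomials are $x_2x_3x_4^{1508}x_5^2$ and
$x_1x_4x_5^{905859}$, and $m_4=752/682110623\approx1/907062$. The value in
\eqref{eq:ELW} is $903/737536085\approx1/816762$.

Call the monomials in \eqref{eq:X} $y_0,\dots,y_{n+1}$, and let $c_j\in\Z^{n+2}$
list the exponents of $x_j$ in them:
\begin{gather*}
c_0=2\ee_0,\qquad c_i=s_i\ee_i+\ee_n\ \ (i\in I),\qquad
c_i=s_i\ee_i+\ee_{n+1}\ \ (i\in J),\\
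c_n=(u+2)\ee_n+\ee_{n+1},\qquad c_{n+1}=2\ee_n+b\,\ee_{n+1}.
\end{gather*}

\begin{lemma}\label{lem:wf}
The hypersurface $X$ has degree $d$ and is normal and well-formed, with
$-K_X=\cO_X(1)$. The vectors $c_j$ span a sublattice of index $2$ in
$\Z^{n+2}/\Z\one$.
\end{lemma}

\begin{proof}
Substituting the definitions gives
\begin{equation}\label{eq:ids}
\begin{gathered}
2a_n=(u-2)N-u,\qquad 2(N-1)=(u+2)(v-1),\qquad 2r=(u+2)b-2,\\
(u+2)a_n+2N=ur,\qquad a_n+bN=vr.
\end{gathered}
\end{equation}
The second line says that $y_n$ and $y_{n+1}$ have degree $d$. Also
$\sum a_j=(M-1)r+r+1=d+1$.

Suppose that a prime $p$ divides every weight except possibly $a_j$. Then $p\mid d$,
so $a_j\equiv1\pmod p$, and $p$ divides every entry of $c_j$. For $j\ge1$ these
entries are coprime. For $j=0$ we get $p=2$, but $a_n$ is odd. So $\PP$ is
well-formed. Since \eqref{eq:X} has at least three pure powers, $X$ contains no
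toric stratum of codimension $2$, and $X$ is well-formed too.

The matrix $(c_j)$ has determinant $M((u+2)b-2)=2d$. So scaling the variables makes
the coefficients in \eqref{eq:X} general. By Bertini's theorem, the affine cone is
smooth away from $x_0=\dots=x_{n-1}=0$. It is therefore normal, and adjunction gives
$-K_X=\cO_X(1)$. Finally, $\sum a_jc_j=d\one$ and the $a_j$ are coprime, so the
index is $2d/d=2$.
\end{proof}

\section{Exceptionality and computation of the minimal log discrepancy}\label{sec:mld}

The monomials $y_i$ map $X$ rationally to $\PP^n=\{\sum y_i=0\}\subset\PP^{n+1}$.
Let $H_i=\{y_i=0\}$, so that $\sum H_i$ has simple normal crossings. By Lemma
\ref{lem:wf}, the part of $X$ in the torus is an \'etale double cover of
$\PP^n\setminus\bigcup H_i$. Let $\pi:W\to\PP^n$ be the normalization in
$\mathbb C(X)$. The function $y_0y_n\prod_Iy_i/y_{n+1}^{|I|+2}$ is the square of a
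Laurent monomial in the $x_j$. Hence it defines the cover, and $\pi$ is unramified
over the generic point of $H_{n+1}$.

For $q\in\Q^{n+2}$ with $\sum q_i=1$, put
\[
z_j=1-q\cdot c_j,\qquad D_q=\sum z_j\dv_X(x_j),\qquad B_q=\sum(1-q_i)H_i.
\]
Let $\omega$ be the invariant volume form on the torus of $\PP^{n+1}$. The residue
of the multivalued form $\omega\prod y_i^{q_i}/\sum y_i$ has divisor $-B_q$ on
$\PP^n$ and $-D_q$ on $X$. So if $\ord_E$ restricts to $e\ord_F$ on
$\mathbb C(\PP^n)$, then
\begin{equation}\label{eq:crepant}
a_E(X,D_q)=e\,a_F(\PP^n,B_q).
\end{equation}

The condition $\sum q_i=1$ is equivalent to $\sum a_jz_j=1$. Let $Q_n$ be the simplex
where all $z_j\ge0$. Its vertex $q^*$ with $z_{n+1}=1/N$ is
\[
q^*_0=\frac12,\quad q^*_n=\frac{v-1}{2N},\quad q^*_{n+1}=\frac1N,\quad
q_i^*=\frac{1-q_n^*}{s_i}\ (i\in I),\quad q_i^*=\frac{1-q_{n+1}^*}{s_i}\ (i\in J).
\]
Its last coordinate is strictly the smallest. Write $D^*=D_{q^*}$. By
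\eqref{eq:crepant}, $(X,D^*)$ is klt, and so is $X$. Let $q^\dagger$ be the vertex
with $z_n=1/a_n$.

\begin{lemma}\label{lem:vertex}
We have
\begin{equation}\label{eq:dagger}
2Na_n(q^\dagger-q^*)=u\Bigl(\ee_{n+1}-\sum_{J}\frac{\ee_i}{s_i}\Bigr)
-v\Bigl(\ee_n-\sum_I\frac{\ee_i}{s_i}\Bigr).
\end{equation}
Moreover $\max_{Q_n}q_{n+1}=q^\dagger_{n+1}=m_n$. The numbers
$\eta_i=\max_{Q_n}(q_i-q_i^*)$ have sum $\eta<1/(2N)$.
\end{lemma}

\begin{proof}
Let $q\in Q_n$, $\delta=q-q^*$ and $z'=1/N-z_{n+1}\in[0,1/N]$. Pairing $\delta$ with
$c_n$ and $c_{n+1}$ and solving gives
\[
\delta_n=-\frac{bz_n+z'}{2r}\le0,\qquad \delta_{n+1}=\frac{(u+2)z'+2z_n}{2r}\ge0.
\]
Both are largest in absolute value at $q^\dagger$. By \eqref{eq:ids}, their values
there are $-v/(2Na_n)$ and $u/(2Na_n)$. For the other coordinates we have
$2\delta_0=-z_0$, $s_i\delta_i=-\delta_n-z_i$ on $I$, and
$s_i\delta_i=-\delta_{n+1}-z_i$ on $J$. This proves \eqref{eq:dagger} and
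$\eta\le(u+v)/(2Na_n)<1/(2N)$. Finally,
$q^\dagger_{n+1}=(2a_n+u)/(2Na_n)=(u-2)/(2a_n)=m_n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Let $D\sim_\Q-K_X$ be effective. Write $D=\frac1m\dv(g)$, where $g$ has degree $m$
and $N\mid m$. The function $\phi=g/x_{n+1}^{m/N}$ is a linear combination of Laurent
monomials $\prod y_i^{-m(q_i-q_i^*)}$ with $q\in Q_n$. So
\[
\Gamma=\tfrac1m\dv_W\phi+\pi^*\sum\eta_iH_i
\]
is effective. We have $\Gamma\le\pi^*\pi_*\Gamma$, and $\pi_*\Gamma$ has degree
$2\eta$. With $E,F,e$ as in \eqref{eq:crepant},
\[
\tfrac1m\ord_E\phi\le e\ord_F(\pi_*\Gamma)\le2\eta e\,a_F(\PP^n,0)
\le2\eta N\,a_E(X,D^*).
\]
The second inequality holds because an effective divisor of degree $1$ on $\PP^n$
is lc. The third holds because $B_{q^*}\le(1-\frac1N)\sum H_i$. Hence
$a_E(X,D)\ge(1-2\eta N)a_E(X,D^*)>0$, and $X$ is exceptional.

Let $E_0$ lie over $H_{n+1}$. Then $a_{E_0}(X,0)=q_{n+1}+\ord_{E_0}D_q$ for every
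$q\in Q_n$. The divisors $\dv_X(x_j)$ have no common point, so $\ord_{E_0}D_q$
vanishes at some vertex. Thus $a_{E_0}(X,0)=\max_{Q_n}q_{n+1}=m_n$. For $E$ not over
$H_{n+1}$, formula \eqref{eq:crepant} gives $a_E(X,D^*)>1/N$. Since
$N(K_X+D^*)\sim0$, it follows that $a_E(X,0)\ge2/N>m_n$. So $\mld(X)=m_n$.

By \eqref{eq:ids},
\begin{equation}\label{eq:invm}
\frac1{m_n}=N-\frac u{u-2},\qquad 2N=uv+2v-u.
\end{equation}
Hence $1/m_n\sim uv/2\sim\frac5{18}s_n^2$. For $n\ge4$ we have $M\ge1806$ and
$1/m_n>uv/2>0.27M^2>(s_n^2+3s_n)/4$. The last number exceeds the reciprocals of both
expressions in \eqref{eq:ELW}.
\end{proof}

\section{Optimality among toric hypersurfaces}\label{sec:optimal}

We prove Theorem \ref{thm:B}. The variety $X_n$ is a nondegenerate toric
hypersurface, so only the lower bound is at issue. Suppose that it fails for
infinitely many $n$. Lemma \ref{lem:toric} then gives $P$, $Q$ and $\xi$ with
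\begin{equation}\label{eq:contra}
\max_{p\in Q}A_p(\xi)<m_n.
\end{equation}
We let $n\to\infty$ and pass to subsequences freely. All implied constants are
absolute. We will recover the vectors $c_0,\dots,c_n$ of Section \ref{sec:examples};
until Step 6, the symbols $c_j$ denote unknown vectors.

\subsection*{Step 1: product--sum inequalities}
Let $p\in Q$ minimize $A_p(\xi)$, with value $\epsilon>0$. By linear programming
duality, $\xi+\sum\beta_jc_j=0$ for some $\beta_j>0$ and $c_j\in\mathcal V$ with
$A_p(c_j)=1$. Write $p=\sum q_ip_i$, where the $p_i$ are affinely independent lattice
points of $P$, $q_i>0$ and $\sum q_i=1$. Give $x\in\Lambda$ the coordinates
$x_i=A_{p_i}(x)\in\Z_{\ge0}$, so that $A_p(x)=q\cdot x$. Let $c_{ij}$ be the $i$th
coordinate of $c_j$.

Since $0<\epsilon<1$, some but not all of the $\xi_i$ vanish. Number the vanishing
ones $0,\dots,l$, with $q_0\ge\dots\ge q_l$. Then $l\le n$. The number
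$\xi_i+\sum_j\beta_jc_{ij}$ is independent of $i$, so it equals
$\epsilon+\sum\beta_j$. Dividing the $\beta_j$ by it, we get $w_j>0$ with
\[
\sum_jc_{ij}w_j=1\quad(i\le l),\qquad\sum w_j<1.
\]
For $k=l,l-1,\dots,0$ in turn, consider the nonnegative solutions of the equations
with $i\le k$ whose support lies in that of the previous solution. Let $w^{(k)}$ be
a vertex of this polyhedron that minimizes $\sum w_j$. Put
\[
\gamma_k=1-\sum_jw^{(k)}_j>0,\qquad\delta_k=1-\sum_{i\le k}q_i,\qquad
\Pi_k=q_0\cdots q_k,\qquad\lambda_k=\delta_k/\Pi_k.
\]
By Cramer's rule, $\gamma_k\ge1/|\det C|$ for a nonsingular square submatrix $C$ of
$(c_{ij})_{i\le k}$. Multiplying row $i$ by $q_i$ gives a nonnegative matrix with
column sums at most $1$, whose determinant is at most $1$ in absolute value. So
$\gamma_k\ge\Pi_k$. Since $q\cdot c_j=1$,
\begin{equation}\label{eq:deltagamma}
\delta_k=\gamma_k+\sum_{i>k}q_i\sum_jc_{ij}w_j^{(k)}.
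\end{equation}
In particular $\lambda_k\ge1$.

\subsection*{Step 2: stability}
Put $\Delta_k=\delta_k-1/M_{k+1}$, $\theta_k=\log(M_{k+1}\Pi_k)$ and
$\varphi(x)=\log x-1+1/x\ge0$. Then $\log(M_{k+1}\delta_k)=\theta_k+\log\lambda_k$.
Since $q_i-1/s_i=\Delta_{i-1}-\Delta_i$, with $\Delta_{-1}=0$, summation by parts
gives
\begin{equation}\label{eq:abel}
\theta_k=\sum_{i\le k}\varphi(s_iq_i)
+\sum_{i<k}\Delta_i\Bigl(\frac1{q_{i+1}}-\frac1{q_i}\Bigr)-\frac{\Delta_k}{q_k}.
\end{equation}
If $k$ were the first index with $\Delta_k<0$, then $\theta_k>0$, and so
$M_{k+1}\delta_k>1$, which is absurd. So all $\Delta_k\ge0$.

Now $1/M_{l+1}\le\delta_l\le\epsilon<4/M_{n+1}$ forces $l=n$. The coordinates
therefore identify $\Lambda$ with a sublattice of $\Z^{n+2}/\Z\one$ of finite index
$h$. We have $\xi=\rho\,\ee_{n+1}$ and $\epsilon=\rho\delta_n$, where $\rho$ is the
order of $\ee_{n+1}$ modulo $\Lambda$.

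We have $\theta_n\le\log4$ and $q_n=\delta_{n-1}-\delta_n\ge1/(2M_n)$. So
\eqref{eq:abel} gives $\varphi(s_iq_i)\le2$, that is, $q_i\asymp1/s_i$ uniformly for
$i\le n$. It follows that $M_{k+1}\delta_k=O(1)$ and, for $k<n$, that
$\delta_k=q_{k+1}(1+O(1/s_{k+1}))$. Hence
\begin{equation}\label{eq:rec}
\theta_{k+1}=2\theta_k+\log\lambda_k+O(1/s_{k+1}).
\end{equation}
By \eqref{eq:abel}, $\theta_k\ge-\Delta_k/q_k\ge-O(\log(M_{k+1}\delta_k)/s_k)$. Thus
the $\lambda_k$ are bounded, and $\theta_k\ge-O(\log\lambda_k/s_k)$. Iterating
\eqref{eq:rec} now gives, for $k_0\le n-2$,
\begin{equation}\label{eq:sum}
\theta_{n-1}\ge\bigl(1-O(1/s_{k_0})\bigr)\sum_{k=k_0}^{n-2}\log\lambda_k-O(1/s_{k_0+1}).
\end{equation}
It also gives $\theta_k\le2^{k-n}\theta_n+O(1/s_{k+1})$. Taking $k=\lfloor n/2\rfloor$
in \eqref{eq:abel}, we find that $q_i\to1/s_i$ and $\lambda_i\to1$ for each fixed $i$.

\subsection*{Step 3: a formula for $\epsilon$}
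For large $n$ we have $\lambda_kq_k<1$ for all $k$, so
$\gamma_k\le\delta_k<\Pi_{k-1}\le\gamma_{k-1}$. Thus $w^{(k)}\ne w^{(k-1)}$. The
columns in the support of $w^{(k-1)}$ are independent in rows $0,\dots,k-1$, so the
supports are strictly nested. The support of $w^{(k)}$ has at most $k+1$ elements.
We may therefore number the columns so that it is $\{0,\dots,k\}$. Put
\[
C_k=(c_{ij})_{i,j\le k},\quad R_k=(q_ic_{ij})_{i,j\le k},\quad
h_k=\gamma_k|\det C_k|,\quad\tau_{k+1}=1-\gamma_k/\delta_k.
\]
Then $h_k=|\det(C_k-\one\one^T)|$ is a positive integer. By \eqref{eq:deltagamma},
\begin{equation}\label{eq:lambda}
\lambda_k=\frac{h_k}{|\det R_k|\,(1-\tau_{k+1})},\qquad
\tau_{k+1}\ge\bigl(1-O(1/s_{k+1})\bigr)\sum_{j\le k}c_{k+1,j}w_j^{(k)}.
\end{equation}
The preimage in $\Z^{n+1}$ of the image of $\Lambda$ in $\Z^{n+1}/\Z\one$ has index
$h/\rho$. It contains the columns of $C_n-\one\one^T$, so $h$ divides $\rho h_n$.

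Write $\ell(x)=-\log(1-x)$. From \eqref{eq:rec} and \eqref{eq:lambda},
\begin{multline}\label{eq:total}
\log(M_{n+1}\epsilon)=\log(\rho h_nh_{n-1})-\log|\det R_n\det R_{n-1}|\\
+\ell(\tau_{n+1})+\ell(\tau_n)+2\theta_{n-1}+O(1/s_n).
\end{multline}
Let $\kappa=0$ for even $n$ and $\kappa=3/(10s_{n-1})$ for odd $n$. By
\eqref{eq:contra} and \eqref{eq:invm},
\begin{equation}\label{eq:budget}
\log(M_{n+1}\epsilon)\le\log\tfrac{18}5+\kappa+O(1/s_n).
\end{equation}
We also record the sum of the tangent line bounds for $\ell$ at $1/3$ and $1/6$:
\begin{equation}\label{eq:tangent}
\ell(x)+\ell(y)\ge\log\tfrac95+\tfrac3{10}(x-\tfrac13)+\tfrac65(x+y-\tfrac12).
\end{equation}

\subsection*{Step 4: the constant $18/5$}
Consider a nonnegative square matrix with column sums at most $1$ and determinant
$\pm1+o(1)$. By Hadamard's inequality, each column has an entry $1-o(1)$, and these
entries lie in different rows. Hence, by induction on $k$:
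\begin{equation}\label{eq:had}
\text{if $|\det R_k|\to1$ uniformly for $k\le k_1$, then $q_kc_{kk}\to1$ uniformly for $k\le k_1$.}
\end{equation}
For fixed $j$, this gives $c_{jj}=s_j$, and the $j$th column of $(q_ic_{ij})$ tends
to $\ee_j$ in $\ell^1$. The entries of $R_k^{-1}$ are bounded, since the cofactors are
at most $1$ and $|\det R_k|\ge1/\lambda_k$. For fixed $i_0$, the vector
$R_kw^{(k)}=(q_0,\dots,q_k)^T$ is within $1/M_{i_0+1}+o(1)$, in $\ell^1$, of the
combination of the columns $i\le i_0$ with coefficients $q_i$. So
$w_j^{(k)}\to1/s_j$ when $j$ is fixed and $k\to\infty$.

Fix $j$ with $s_j\nmid h$. Then $s_j\ee_j$ is not a primitive vector of $\Lambda$,
so $c_{ij}>0$ for some $i\ne j$. Necessarily $i\to\infty$. By \eqref{eq:lambda}, this
entry contributes $1/s_j-o(1)$ to $\tau_i$. If $i\le n-1$, it contributes as much to
$\theta_{n-1}$, by \eqref{eq:sum}.

Let $\sigma,\sigma',\sigma''\ge0$ be the limits of $\tau_{n+1},\tau_n,\theta_{n-1}$.
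We have shown that the numbers $1/s_j$ with $s_j\nmid h$ split into three sets, with
sums at most $\sigma,\sigma',\sigma''$. By \eqref{eq:total} and \eqref{eq:budget},
\[
\log h+\ell(\sigma)+\ell(\sigma')+2\sigma''\le\log\tfrac{18}5.
\]
So $h\le3$. If $h=3$, one set contains $1/2$, and the left side is at least $\log6$.
If $h=1$, then $\sigma+\sigma'+\sigma''\ge1$, and the bound
$\ell(x)\ge\log2+2x-1$ makes the left side at least $\log4$.

So $h=2$ and $\sigma+\sigma'+\sigma''\ge1/2$. As $2/3>\log\frac95$, the term $1/3$
is counted in $\sigma$ or $\sigma'$. Now \eqref{eq:tangent} forces
$\{\sigma,\sigma'\}=\{\frac13,\frac16\}$ and $\sigma''=0$. By \eqref{eq:total},
$\rho h_n=2$, $h_{n-1}=1$, and $|\det R_n|$ and $|\det R_{n-1}|$ tend to $1$. By
\eqref{eq:sum}, $\lambda_k\to1$ uniformly for $k\le n-2$. We conclude that
\[
\rho h_n=h=2,\qquad h_k=1\ \ (k<n),\qquad q_kc_{kk}\to1\ \text{ uniformly for }k\le n.
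\]
Also $c_0=2\ee_0$, since another entry would contribute $1/2$ to one of the limits.

\subsection*{Step 5: the matrix is triangular}
Suppose that there is an index $j\le n-1$ such that
\begin{enumerate}
\item[(i)] $c_{kj}>0$ for some $k$ with $j<k\le n-1$, or
\item[(ii)] $c_{jk}>0$ for some $k$ with $j<k\le n$.
\end{enumerate}
Take the smallest such $j$. By Step 4, $j\to\infty$. The matrix $C_j$ is diagonal,
and $h_0=\dots=h_j=1$ shows that its entries are $s_0,\dots,s_j$. Thus
$w_i^{(k)}=1/s_i$ for $i<j$ and $k\ge i$. Since $w_i^{(k)}\le1/c_{ii}\le2q_i$ for
$i>j$, row $j$ gives $w_j^{(k)}=(1+o(1))/s_j$.

Each column $i$ with $1\le i<j$ has a positive entry in row $n$ or $n+1$, by
primitivity. So \eqref{eq:lambda} and \eqref{eq:tangent} give
\[
\ell(\tau_{n+1})+\ell(\tau_n)\ge\log\tfrac95-(\tfrac65+o(1))/s_j.
\]
In case (i), \eqref{eq:lambda} and \eqref{eq:sum} with $k_0=k-1$ give
$\theta_{n-1}\ge(1-o(1))/s_j$.

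If (i) fails, then column $j$ also has an entry in row $n$ or $n+1$. So
$\ell(\tau_{n+1})+\ell(\tau_n)\ge\log\frac95-o(1/s_j)$. By (ii),
$q_kc_{kk}\le1-q_j$. If $j\le n-2$, Hadamard's inequality gives
$-\log|\det R_n|\ge(1-o(1))/s_j$, while $\theta_{n-1}\ge-o(1/s_j)$. If $j=n-1$, then
$R_{n-1}$ is diagonal and $\theta_{n-1}=\log\det R_{n-1}$. The Schur complement
$\det R_n/\det R_{n-1}$ is then positive and at most $q_nc_{nn}\le1-q_j$.

In every case \eqref{eq:total} is at least $\log\frac{18}5+(\frac45-o(1))/s_j$. This
contradicts \eqref{eq:budget}, so there is no such $j$.

\subsection*{Step 6: the last two rows}
We now have, for $1\le j<n$,
\[
c_0=2\ee_0,\qquad c_j=s_j\ee_j+t_j\ee_n+t_j'\ee_{n+1},\qquad c_n=c\,\ee_n+t\,\ee_{n+1},
\]
with $t_j+t_j'\ge1$ and $t\ge1$ by primitivity. Put $u'=M(1-\sum t_j/s_j)$ and
$v'=M(1-\sum t_j'/s_j)$. Then $h_n=c-u'$ and
$u'q_n+v'q_{n+1}=1=cq_n+tq_{n+1}$. Solving and using \eqref{eq:invm}, we get
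\begin{equation}\label{eq:last}
u'v'+h_nv'-tu'=2/\epsilon>uv+2v-u-3.
\end{equation}
Let $\chi:\Z^{n+2}/\Z\one\to\Z/2$ have kernel $\Lambda$, and put
$\chi_i=\chi(\ee_i)$. As $c_0$ is primitive, $\chi_0=1$. The relations
$\chi(c_j)=\chi(\one)=0$ give
\begin{equation}\label{eq:parity}
\Bigl(1+\sum t_j\Bigr)\chi_n+\Bigl(1+\sum t_j'\Bigr)\chi_{n+1}=1.
\end{equation}

One of $t_1,t_1'$ is positive. Write the corresponding sum, $\sum t_j/s_j$ or
$\sum t'_j/s_j$, as $\frac13+x$, and put $y=\sum(t_j+t_j'-1)/s_j$. Both $x$ and $y$
are nonnegative integer combinations of $1/s_1,\dots,1/s_{n-1}$. By
\eqref{eq:tangent} and \eqref{eq:last},
\[
\tfrac3{10}x+\tfrac65y\le\kappa+O(1/s_n).
\]
So $y=0$. For even $n$ we get $x=0$. For odd $n$ we get $x\in\{0,1/s_{n-1}\}$, and
\eqref{eq:parity} excludes $x=0$. Hence $(t_j)$ and $(t'_j)$ are the indicator
functions of $I$ and $J$, in some order.

Suppose that $(u',v')=(v,u)$. For odd $n$, the left side of \eqref{eq:last} is at
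most $uv+2u-v$. For even $n$, \eqref{eq:parity} gives $\chi_{n+1}=1$, so $\rho=2$ and
$h_n=1$, and the left side is at most $uv+u-v$. Both bounds contradict
\eqref{eq:last}. So $(u',v')=(u,v)$, and \eqref{eq:last} forces $h_n=2$ and $t=1$.

Therefore $c_0,\dots,c_n$ are the vectors of Section \ref{sec:examples}, and $q=q^*$.
Also $\rho=1$, $\chi_{n+1}=0$ and $\chi_n=1$. The vector $c_{n+1}=2\ee_n+b\ee_{n+1}$
lies in $\Lambda$. By Lemma \ref{lem:wf}, $c_0,\dots,c_{n+1}$ generate $\Lambda$.

\subsection*{Step 7: the remaining rays}
Let $p^\dagger=\sum q_i^\dagger p_i$. Then $A_{p^\dagger}(\xi)=m_n$. We will show
that $p^\dagger\in Q$, which contradicts \eqref{eq:contra}.

Let $x\in\mathcal V$. Write its coordinate vector as
$\alpha\one-\sum_{j\le n+1}\beta_jc_j$ with integer coefficients. It follows that
$q^*\cdot x=1-k/N$ for an integer $k\equiv-\beta_{n+1}\pmod N$, and $k\ge0$ since
$p\in Q$. As $q_i^*\ge1/(2s_i)$ for $i<n$, we have $\sum_{i<n}x_i/s_i\le2$. We must
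prove that $(q^\dagger-q^*)\cdot x\le k/N$.

If $k\ge1$, then by \eqref{eq:dagger} it is enough to show that
\[
ux_{n+1}-vx_n+v\sum_Ix_i/s_i\le k(ub-2v).
\]
For $k\ge2$ this is clear from $x_{n+1}\le N$. Let $k=1$. If $x_i>0$ for some $i<n$,
then $x_{n+1}\le N-N/(2s_{n-1})\le b-10$, and the inequality follows. Otherwise
$x=x_n\ee_n+x_{n+1}\ee_{n+1}$. Here $x_n$ is even because $\chi(x)=0$, and nonzero
because $x$ is primitive. So $x_n\ge2$ and $x_{n+1}\le b$, as needed.

Finally let $k=0$. Using $\sum a_jc_j=d\one$ and $a_{n+1}=N$, we may assume that
$\beta_{n+1}=0$. Then $(q^\dagger-q^*)\cdot x=\beta_n/a_n$. Suppose that
$\beta_n\ge1$. For $j<n$ we have $\beta_j=(\alpha-x_j)/s_j$. So $x_n\ge0$ gives
\[
\alpha u/M\ge(u+2)\beta_n-\sum_Ix_j/s_j\ge u.
\]
Thus $\alpha\ge M>x_j$, and all $\beta_j$ with $j\le n$ are positive. We obtain a
positive relation $x+\sum\beta_jc_j=0$ among elements of $\mathcal V$ on which
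$A_p=1$. This confines $Q$ to a hyperplane, which is impossible. So $\beta_n\le0$,
and Theorem \ref{thm:B} is proved. \qed

\section{A lower bound for all exceptional Fano varieties}\label{sec:lower}

The notation of Sections \ref{sec:toric}--\ref{sec:optimal} is no longer in force.
Theorem \ref{thm:C} will follow from this estimate.

\begin{theorem}\label{thm:sesh}
There is an absolute constant $C$ with the following property. If $(S,\Delta)$ is a
projective klt pair of dimension $k$ with standard coefficients and $L=K_S+\Delta$
is ample, then $\eps(L)\ge2^{-C2^k}$.
\end{theorem}

We write $x\lesssim y$ if $x\le2^{f(k)}y$ for a polynomial $f$ with absolute
coefficients. For $\Q$-divisors $L_\bullet=(L_1,\dots,L_p)$, put
$\Delta(L_\bullet)=\sum(1-1/r_E)E$, where $r_E$ is the least common denominator of
their coefficients along $E$. If $L=K+B$ and the coefficients of $B$ are less than
$1$, then $B\le\Delta(L)$. Equality holds when $B$ is standard.

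\subsection{Moving subvarieties}
Let $H$ be an ample $\Q$-Cartier divisor on a normal projective variety $W$ of
dimension $d\le2k+1$. For $e>0$, put $\Phi_W(e)=\prod_i\min(1,\eps_i/e)$.

\begin{lemma}\label{lem:moving}
Let $F\subset W$ be moving, of dimension $j$. Then $\eps_i(H|_F)\ge\eps_i$ for
$i\le j$, and $H^j\cdot F\ge\eps_1\cdots\eps_j$. If $(W,B)$ is sub-lc, then
$(K_W+B)|_F=K_F+B_F$ for a suitable canonical divisor $K_F$, where $(F,B_F)$ is
sub-lc, and sub-klt over the sub-klt locus of $(W,B)$.
\end{lemma}

\begin{proof}
For the first claim, restrict divisors to $F$ and apply (P1). For the second, view
$F$ as a general fiber of a family whose total space is generically finite over $W$.
Pull back $K_W+B$ crepantly to a log resolution of the total space, and restrict to
the fiber.
\end{proof}

\begin{lemma}\label{lem:leaf}
Let $L_\bullet$ be $\Q$-Cartier, and let $\Theta\ge\Delta(L_\bullet)$ with
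$K_W+\Theta$ $\Q$-Cartier. For $e>0$ there is a moving $F\subset W$, of dimension
$j$, such that:
\begin{enumerate}
\item $\#\{i:\eps_i<4^{-d-1}e\}\le j\le\#\{i:\eps_i<e\}$ and
$H^j\cdot F\lesssim e^j\Phi_W(e)$;
\item if $j>0$, then $w(H|_F)\lesssim\eps_j$, and
$K_F+\Theta_F\sim_\Q(K_W+\Theta+aH)|_F$ for some $0\le a\lesssim1/e$ and
$\Theta_F\ge\Delta(L_\bullet|_F)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $e'\in[4^{-d}e,e]$ so that $[e'/4,e')$ contains no $\eps_i$. Let $j$ be the
number of $\eps_i$ below $e'$, and let $F\ni x$ be a $j$-dimensional component of
$\mathrm{Bs}_{e'/4}$. For $i=d,\dots,j+1$ in turn, choose a general $D_i\sim_\Q H$
with $\mult_xD_i>\frac34\eps_i$. These divisors meet properly near $x$, and
$\mult_FD_i\ge\eps_i/2$ by (P1). So $H^j\cdot F\prod_{i>j}(\eps_i/2)\le H^d$, which
gives $H^j\cdot F\lesssim\eps_1\cdots\eps_j$. This proves (1). With Lemma
\ref{lem:moving} and (P1) on $F$, it also bounds the width.

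For the rest we may assume $0<j<d$. The variety $F$ is a component of
$\mathrm{Bs}_{3e'/4}$, and the divisors defining that locus have multiplicity at
least $e'/2$ along $F$. So there is an effective $\Gamma\sim_\Q a_0H$, with
$a_0\le2d/e'$, which near the generic point of $F$ is lc with non-klt locus $F$.

Adding Cartier divisors to the $L_i$, we may assume that each $mL_i$ is very ample.
Choose general $A_i=mL_i+\dv\phi_i\ge0$, and put $A=(1-\frac1m)\sum A_i$. Let
$\pi:\tilde W\to W$ be the normalization in the field generated by the
$\phi_i^{1/m}$, and let $\tilde F$ be a component over $F$. The cover is \'etale
over the generic point of $F$. Computing ramification indices gives
\[
K_{\tilde W}=\pi^*\bigl(K_W+\Delta(L_\bullet)+A\bigr),\qquad
K_{\tilde F}=\pi^*\bigl(K_F+\Delta(L_\bullet|_F)+A|_F\bigr).
\]
Apply (P2) to $\pi^*(\Theta-\Delta(L_\bullet)+\Gamma)$ and a small multiple of
$\pi^*H$. Then push forward to $F$ and cancel $A|_F$.
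\end{proof}

\begin{lemma}\label{lem:jets}
For arbitrarily large $m$, the map
$H^0(mH)\to\cO_x/\mathfrak m_x^{\lfloor em\rfloor}$ has rank
$\gtrsim(em)^d\Phi_W(e)$.
\end{lemma}

\begin{proof}
By (P1), for some $p$ there is a system of parameters $f_1,\dots,f_d\in H^0(pH)$ at
$x$ with $\ord_xf_i\ge p\eps_i/2$. We may also choose $f_0\in H^0(pH)$ with
$f_0(x)\ne0$, and sections $g_\alpha$ of some $m_0H$ that span
$\cO_x/(f_1,\dots,f_d)$. The products
$g_\alpha f_0^{dq-|\beta|}\prod_{i\ge1}f_i^{\beta_i}$ with $\beta_i<q$ span
$\cO_x/(f_1^q,\dots,f_d^q)$. So for $m=m_0+dpq$, the rank is at least the colength of
$(f_1^q,\dots,f_d^q)+\mathfrak m_x^{\lfloor em\rfloor}$. Put
$d_i=\lfloor pq\eps_i/2\rfloor$. By semicontinuity, the colength does not increase if
we replace each $f_i^q$ by a general element of $\mathfrak m_x^{d_i}$. The initial
forms are then a regular sequence. So the colength becomes the number of exponents
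$\beta$ with $\beta_i<d_i$ and $|\beta|<\lfloor em\rfloor$, which gives the bound.
\end{proof}

\subsection{An estimate along the diagonal}
For ample $\Q$-Cartier divisors $A_0,A_1$ on a normal projective variety $T$, let
\[
\pi:\PP(A_0,A_1)=\operatorname{Proj}_T\bigoplus_{m\ge0}\bigoplus_{i+j=m}
\cO_T(\lfloor iA_0+jA_1\rfloor)\,t^j\longrightarrow T.
\]
This is the coarse space of an orbifold $\PP^1$-bundle. It has disjoint sections
$D_0,D_\infty$ and an ample divisor $H=D_\infty+\pi^*A_0$, and
\[
\dv t=D_0-D_\infty+\pi^*(A_1-A_0),\qquad
K+D_0+D_\infty=\pi^*\bigl(K_T+\Delta(A_1-A_0)\bigr).
\]
We often omit pullbacks from the notation. For an ample $L$ on $G$, define
\[
Y_G=\PP(L,2L)\ \text{ over }G,\qquad Z=\PP(L_1+2L_2,\,2L_1+L_2)\ \text{ over }G\times G.
\]
Here $L_i=p_i^*L$, where $p_1,p_2$ are the projections. The general fibers of
$p_i:Z\to G$ are copies of $(Y_G,H)$. The divisors $H-L$ on $Y_G$ and $H-L_i$ on $Z$
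are nef, and $L,L_i$ are integral there.

\begin{proposition}\label{prop:diag}
Let $(G,B)$ be a projective sub-klt sub-pair of dimension $g\le k$, with $L=K_G+B$
ample of width $w$. Suppose that $K_G+\Delta(L)\preceq aL$. If $w\le e\le1/(10ga)$,
then $\Phi_Z(e)\lesssim L^g/e^g$.
\end{proposition}

\begin{proof}
Let $G'$ be a log resolution, and let $\cG$ be the smooth root stack of
$(G',\Delta(L|_{G'}))$. Then $L$ is a line bundle on $\cG$, and $K_\cG\ge L$. So (P3)
applies to $\Omega=\Omega_\cG$. We need two consequences.

\smallskip
(a) \emph{A nonzero section of $mL\otimes\Omega^{\otimes i}$ vanishes to order
$\nu\le(g-1)i+(m+ai)w$ at a very general point $x$.}

Blow up $x$, with exceptional divisor $E_x$. The section maps $\nu E_x-mL$ to the
$i$th tensor power of the new cotangent bundle. By (P3) and the duality between
movable curves and pseudo-effective divisors, $mL+i(K_\cG+(g-1)E_x)-\nu E_x$ is
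pseudo-effective. Add a small multiple of $L$ and push forward to $G$ to get (a).

\smallskip
(b) \emph{For large $m$ and $ai\le m$, we have
$h^0(mL\otimes\Sym^i\Omega)\lesssim\operatorname{rk}(\Sym^i\Omega)\,m^gL^g$.}

Let $\tilde G\to G$ be the normalization in an adapted cover, of degree $\delta$, and
put $\mathcal E=mL\otimes\Sym^i\Omega$. Choose $m_0$ so that $H^0(\tilde G,m_0L)$
contains $\delta$ sections independent over $\mathbb C(G)$. Then
$\delta h^0(\mathcal E)\le h^0(\tilde G,\mathcal E\otimes m_0L)$, with the sheaves
extended reflexively. Let $\Gamma\subset\tilde G$ be a general complete intersection
curve of members of $|pL|$, for a fixed large $p$. By (P3) and the restriction
theorem \cite{Fle}, $\mu_{\max}(\Omega|_\Gamma)\le aL\cdot\Gamma$. Filter the sections
by their order along $\Gamma$, whose conormal bundle is $\cO(-pL)^{\oplus(g-1)}$. A
bundle on a curve has no sections if $\mu_{\max}<0$, and at most
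$\operatorname{rk}\cdot(\mu_{\max}+1)$ otherwise. With $m'=m+m_0+ai$, we obtain
\[
h^0(\tilde G,\mathcal E\otimes m_0L)\le\operatorname{rk}\mathcal E\cdot
(m'/p+1)^{g-1}(m'p^{g-1}\delta L^g+1),
\]
which proves (b).

\smallskip
Let $\cZ\to\cG\times\cG$ be the $\mathbb G_m$-bundle of $L_1-L_2$. The space
\[
V=H^0(Z,mH)=\bigoplus_{j=0}^mH^0((m+j)L)\otimes H^0((2m-j)L)\,t^j
\]
consists of sections of a line bundle on $\cZ$. The diagonal lifts to an unramified
map $\cG\to\cZ$, given by $x\mapsto(x,x,1)$. Its conormal bundle is an extension of
$\cO$ by $\Omega$, and $mH$ restricts to $3mL$ on it. Put $\tau=10ge$. By (b), the
sections vanishing to order at least $\tau m$ along it form a subspace of $V$ of
codimension
\[
c\lesssim(em)^{g+1}m^gL^g.
\]

Let $\mathcal J$ be the bundle of jets of $mH$ of order less than $\lfloor em\rfloor$
on $\cZ$, and let $r$ be the generic rank of $V\to\mathcal J$. By Lemma
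\ref{lem:jets}, it suffices to prove $r<2c$. Suppose not. Choose $r$ eigenvectors of
$\mathbb G_m$ in $V$ whose jets are generically independent. Their wedge is a nonzero
eigensection of $\bigwedge^r\mathcal J$. After a change of basis, at least half of
the sections vanish to order $\tau m$ along the diagonal. So the wedge vanishes there
to order at least $r(\tau-e)m/2$.

The bundle $\bigwedge^r\mathcal J$ has an invariant filtration by subbundles whose
graded pieces are direct summands of bundles
$rmH\otimes p_1^*\Omega^{\otimes i_1}\otimes p_2^*\Omega^{\otimes i_2}$ with
$i_1+i_2\le rem$. Take the leading nonzero component of the wedge. It has at least
the same vanishing order. Being an eigensection, it is a power of $t$ times a tensor
on $\cG\times\cG$, with values in $m_1L_1+m_2L_2$ for some $m_1\le2rm$. Restrict it
to $\cG\times\{x\}$ for very general $x$, and apply (a) at $x$. We get
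\[
r(\tau-e)m/2\le(g-1)rem+(2rm+arem)w\le(g+2)rem.
\]
This is false for $\tau=10ge$.
\end{proof}

From now on $(S,\Delta)$ and $L$ are as in Theorem \ref{thm:sesh}, and $Y=Y_S$. The
minima of $S$ and $Y$ are taken with respect to $L$ and $H$.

\begin{proposition}\label{prop:cone}
We have $\min(1,\eps(Y))\lesssim\eps(S)$.
\end{proposition}

\begin{proof}
We choose large constants $\lambda\lesssim1$ and then $\lambda'\lesssim1$. The
implied constants used to choose them do not depend on them.

Let $g$ be the first index with $\eps_{g+1}(S)>\lambda'\eps_g(S)$, or $g=k$ if there
is none. Put $e_0=\lambda'\eps_g(S)\le\lambda'^k\eps(S)$. We may assume $e_0\le1$.
Lemmas \ref{lem:moving} and \ref{lem:leaf} at scale $e_0$ give a $g$-dimensional
moving $G\subset S$ with
\[
L|_G=K_G+B,\qquad K_G+\Theta\sim_\Q aL,\qquad\Theta\ge\Delta(L|_G).
\]
Here $(G,B)$ is sub-klt, $a\lesssim1/e_0$, and $w=w(L|_G)\lesssim\eps_g(S)$. Put
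$e=\lambda w$. For $\lambda'$ large, $10gae\le1$. Since $e\lesssim\eps(S)$, it is
enough to rule out $\eps(Y)\ge\lambda e$. Assume that inequality. Then also
$\eps(Y_G)\ge\lambda e$. Below, $L^g$ is the degree on $G$.

\emph{A moving correspondence.} Apply Lemma \ref{lem:leaf} to $Z$ at scale $e$, with
$L_\bullet=(L_1,L_2)$ and the boundary
$D_0+D_\infty+\sum_ip_i^*(\Theta-\Delta(L|_G))$. Its log canonical class is
$a(L_1+L_2)$. We get a moving $F\subset Z$ of dimension $j$. By Proposition
\ref{prop:diag}, $H^j\cdot F/e^j\lesssim L^g/e^g$.

Let $i=\dim p_1(F)$. Apply Lemma \ref{lem:moving} to $p_1(F)\subset G$ and to the
general fiber of $F\to p_1(F)$. With (P1), this gives
\[
H^j\cdot F\ge H^{j-i}L_1^i\cdot F\ge(\lambda e)^{j-i}\frac{L^g}{g!\,w^{g-i}}.
\]
Hence $\lambda^{(j-i)+(g-i)}\lesssim1$. For $\lambda$ large, this forces $i=j=g$. The
same holds for $p_2$. So both maps $p_i:F\to G$ are generically finite, say of degree
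$n_i$, and $H^g\cdot F\lesssim L^g$.

\emph{Its branch locus is fixed.} Let $(F,B_i)$ be the crepant pullback of $(G,B)$
by $p_i$. It is sub-klt, so $B_i\le\Delta(L_i|_F)\le\Theta_F$. By Lemma
\ref{lem:leaf},
\[
(\Theta_F-B_1)\cdot H^{g-1}\le(K_F+\Theta_F)\cdot H^{g-1}\lesssim L^g/(\lambda w).
\]
A moving prime divisor on $G$ has $L$-degree at least $L^g/(g!\,w)$. The prime
divisors of smaller degree form a bounded family that does not cover $G$, so there
are finitely many of them. Let $\Sigma$ be their union with the supports of $K_G$
and $B$.

Let $R\subset F$ be a prime divisor that $p_1$ maps onto a divisor not in $\Sigma$.
Then $R\cdot H^{g-1}\ge L^g/(g!\,w)$. So for $\lambda$ large, $\Theta_F-B_1$ has
coefficient less than $1/2$ along $R$. The coefficient of $B_1$ is $1$ minus the
ramification index. Hence $p_1$ is unramified along $R$, and $\Theta_F$ has
coefficient less than $1/2$. So $L_2$ is integral along $R$, and $B_2\le0$ there.

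\emph{The correspondence cannot move.} The variety $F$ is a general member of a
family $\mathcal F\to T$, with $T$ irreducible, that covers $Z$. After shrinking $T$,
all members have the properties just proved.

Let $\omega$ be a rational top form on $G$ with divisor $K_G$. Let $mL$ be very
ample, let $A\in|mL|$ be general, and let $s$ be a rational $m$-canonical form with
divisor $A-mB$. As $(G,B)$ is sub-klt, $\int_G|s|^{2/m}<\infty$. Put
\[
s_F=\operatorname{Norm}_{p_1}\bigl(p_2^*s/p_1^*\omega^m\bigr)\,\omega^{mn_1}.
\]
Outside $\Sigma$, this form is regular in codimension one and vanishes along
$p_{1*}p_2^*A$. By the inequality of arithmetic and geometric means,
\[
\int_G|s_F|^{2/(mn_1)}\le\frac{n_2}{n_1}\int_G|s|^{2/m}.
\]
So $s_F$ stays in a bounded subset of the finite-dimensional space
$H^0(G,mn_1(K_G+\Sigma))$. It is a rational function of the point of $T$, and hence
it is constant.

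On the other hand, $\mathcal F\to G\times G$ is dominant. So for general $A$, some
component of $p_2^{-1}(A)\subset\mathcal F$ maps by $p_1$ onto a divisor in
$G\times T$ that dominates both factors. The forms $s_F$ are nonzero and vanish along
this divisor, so they are not constant. This is a contradiction.
\end{proof}

\subsection{Induction on the dimension}
Let $\gamma_j$ be the infimum of $\min(1,\eps(L))$ over the pairs in Theorem
\ref{thm:sesh} of dimension at most $j$, with $\gamma_0=1$. We assume inductively
that $\gamma_{k-1}>0$. By passing to the ample model, a $j$-dimensional klt pair with
standard coefficients and big log canonical class has volume at least $\gamma_j^j$.

\begin{lemma}\label{lem:induct}
If $1\le j\le k$ and $e\le\min(1,\eps_{j+1}(Y))$, then
$\Phi_Y(e)\gtrsim\gamma_{j-1}^{j-1}$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:leaf} to $Y$ with $\Theta=0$ and $L_\bullet=(D_0,D_\infty)$. We
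get $F$ of dimension $f\le j$. If $f=0$, then $\Phi_Y(e)\gtrsim1$. Otherwise let
$\partial$ be the reduced support of $(D_0+D_\infty)|_F$. Then
$\partial\le\Theta_F+(D_0+D_\infty)|_F$. As $K_Y+D_0+D_\infty=L$, we have
\[
K_F+\partial\preceq aH\qquad\text{for some }1\le a\lesssim1/e.
\]
It suffices to show that $a^fH^f\cdot F\gtrsim\gamma_{f-1}^{f-1}$.

Suppose first that $F=Y_G$ for a moving $G\subset S$ of dimension $f-1$. Then
$K_F+\partial$ is the pullback of $K_G+\Delta(L|_G)$. Taking a
$\mathbb G_m$-eigensection gives $K_G+\Delta(L|_G)\preceq2aL$. On a log resolution
of $G$, the divisor $K+\Delta(L)$ is big, by Lemma \ref{lem:moving}. Hence
$\gamma_{f-1}^{f-1}\le(2aL)^{f-1}\cdot G\le(2a)^{f-1}H^f\cdot F$.

Otherwise $F\to S$ is generically finite onto its image, so $L|_F$ is big. The pair
$(Y,D_0+D_\infty)$ is plt, and $L\sim D_\infty-D_0$. By Lemma \ref{lem:moving}, we
can write
\[
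K_F+B_F=(D_\infty-D_0)|_F,
\]
with $(F,B_F)$ sub-lc. Away from $\partial$, the divisor $B_F$ is integral and at
most $0$. Let $D$ be the union of $\partial$ and the support of $B_F$. Then
$D-\partial\le\partial-B_F\preceq aH$, so $K_F+D\preceq2aH$.

On a log resolution $F'$, let $D'$ be the reduced sum of the strict transform of $D$
and the exceptional divisors. The divisor
\[
K_{F'}+D'=(D'-B_{F'})+D_\infty-D_0
\]
is big, integral and supported on $D'$. Its positive part $P$ satisfies
$P\le K_{F'}+D'+D_0\preceq K_{F'}+D'+H$.

The movable class $\langle(K_{F'}+D')^{f-1}\rangle$ is positive on $K_{F'}+D'$, and it
vanishes on the divisors in the augmented base locus $\mathbf B_+(K_{F'}+D')$
\cite{BFJ}. So some component $E$ of $P$ is not in that locus. Put
$\Delta'=E+(1-\frac1m)(D'-E)$, with $m$ so large that
$E\not\subset\mathbf B_+(K_{F'}+\Delta')$ and $K_{F'}+D'\preceq2(K_{F'}+\Delta')$. By
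\cite{BCHM}, the plt pair $(F',\Delta')$ has an ample model, which does not contract
$E$. Let $L_c$ be its log canonical divisor. Adjunction to $E$ on this model gives a
klt pair with standard coefficients. Also $L_c\preceq2aH$ on a common resolution, by
the negativity lemma. Therefore
\[
\gamma_{f-1}^{f-1}\le L_c^{f-1}\cdot P\le2L_c^f+L_c^{f-1}\cdot H
\le3(2a)^fH^f\cdot F.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sesh}]
Below, $f(k)$ denotes various polynomials with absolute coefficients. Put
\[
\mu_i=\min(1,\eps_i(Y)),\qquad\beta_j=\sum_{i\le j}\log(\mu_i/\mu_1),\qquad
\ell_j=-\log\gamma_j.
\]
Lemma \ref{lem:induct} with $e=\mu_{j+1}$ reads
\[
j\beta_{j+1}-(j+1)\beta_j\le(j-1)\ell_{j-1}+f(k).
\]
Divide by $j(j+1)$ and sum over $1\le j\le k$. This gives
\[
\beta_{k+1}\le T_k+f(k),\qquad\text{where }
T_k=(k+1)\sum_{i=0}^{k-1}\frac{i\,\ell_i}{(i+1)(i+2)}.
\]

We may assume $\eps(S)\le1$. Every moving subvariety of $Y$ has $H$-degree at least
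the $L$-degree of its image in $S$, and so at least $\eps(S)^k$. By Lemma
\ref{lem:leaf} with $e=1$ and Proposition \ref{prop:cone},
\[
\eps(S)^k\lesssim\Phi_Y(1)=\mu_1^{k+1}\exp(\beta_{k+1})
\lesssim\eps(S)^{k+1}\exp(\beta_{k+1}).
\]
Thus $\ell_k\le T_k+f(k)$. It follows that
\[
T_{k+1}=\frac{k+2}{k+1}T_k+\frac k{k+1}\ell_k\le2T_k+f(k).
\]
Since $\sum f(k)2^{-k}$ converges, $T_k$ and $\ell_k$ are $O(2^k)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
We may assume $\mld(X)<1$. Extract a divisor $E$ computing the mld on a
$\Q$-factorial model $X'$. Then $X'$ is of Fano type, and so is a Mori dream space.
Let $t$ be the largest number such that $-(K_{X'}+tE)$ is pseudo-effective. It is
rational, $t\ge1-\mld(X)$, and $-(K_{X'}+tE)\sim_\Q\Gamma\ge0$. The pair
$(X',tE+\Gamma)$ is crepant to $(X,D)$ for some effective $D\sim_\Q-K_X$. So it is
klt, and $t<1$.

For $t'>t$, a $-(K_{X'}+t'E)$-MMP ends with a Mori fiber space. There are finitely
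many possible outcomes, so one of them occurs for $t'$ arbitrarily close to $t$. On
its general fiber $W$, the divisor $K_W+tE_W$ is nef and $K_W+tE_W+\Gamma_W\equiv0$.
Thus $(W,tE_W)$ is klt, $K_W+tE_W\equiv0$, and $E_W$ is reduced and ample.

On a log resolution $W'$, let $D'$ be the reduced sum of the strict transform of
$E_W$ and the exceptional divisors. For large $m$, the divisor
$K_{W'}+(1-\frac1m)D'$ is big. Let $L$ be the log canonical divisor of its ample
model. By the negativity lemma, $L\preceq K_W+E_W$ on a common resolution. By
\cite{MM}, a very general point of the klt Fano variety $W$ lies on a curve $R$ with
$-K_W\cdot R\le2n$. Hence
\[
\gamma_n\le L\cdot R\le(K_W+E_W)\cdot R\le2n(1-t)/t.
\]
So $\mld(X)\ge1-t\ge\gamma_n/(2n+1)$. The theorem follows from Theorem
\ref{thm:sesh} and $s_n>2^{2^{n-1}}$.
\end{proof}

\begin{thebibliography}{BCHM}

\bibitem[AI]{AI} F.~Ambro and A.~Ito, \emph{Successive minima of line bundles},
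Adv. Math. 365 (2020); arXiv:1901.09341.

\bibitem[Ave]{Ave} G.~Averkov, \emph{On the size of lattice simplices with a single
interior lattice point}, arXiv:1103.0629.

\bibitem[Bir]{Bir} C.~Birkar, \emph{Anti-pluricanonical systems on Fano varieties},
Ann. of Math. 190 (2019).

\bibitem[BCHM]{BCHM} C.~Birkar, P.~Cascini, C.~Hacon and J.~McKernan,
\emph{Existence of minimal models for varieties of log general type},
J. Amer. Math. Soc. 23 (2010).

\bibitem[BFJ]{BFJ} S.~Boucksom, C.~Favre and M.~Jonsson, \emph{Differentiability of
volumes of divisors and a problem of Teissier}, J. Algebraic Geom. 18 (2009).

\bibitem[CP]{CP} F.~Campana and M.~P\u aun, \emph{Foliations with positive slopes and
birational stability of orbifold cotangent bundles}, Publ. Math. IH\'ES 129 (2019);
arXiv:1508.02456.

\bibitem[EKL]{EKL} L.~Ein, O.~K\"uchle and R.~Lazarsfeld, \emph{Local positivity of
ample line bundles}, J. Differential Geom. 42 (1995).

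\bibitem[Ess]{Ess} L.~Esser, \emph{Minimal log discrepancies of hypersurface mirrors},
Forum Math. Sigma 12 (2024), e23.

\bibitem[ELW]{ELW} L.~Esser, J.~Liu and C.~Wang, \emph{Exceptional Fano varieties
with small minimal log discrepancy}, arXiv:2406.03570.

\bibitem[ETW]{ETW} L.~Esser, B.~Totaro and C.~Wang, \emph{Calabi--Yau varieties of
large index}, arXiv:2209.04597.

\bibitem[Fle]{Fle} H.~Flenner, \emph{Restrictions of semistable bundles on projective
varieties}, Comment. Math. Helv. 59 (1984).

\bibitem[HMX]{HMX} C.~Hacon, J.~McKernan and C.~Xu, \emph{ACC for log canonical
thresholds}, Ann. of Math. 180 (2014).

\bibitem[IK]{IK} O.~Izhboldin and L.~Kurliandchik, \emph{Unit fractions},
Amer. Math. Soc. Transl. Ser.~2, 166 (1995).

\bibitem[Kho]{Kho} A.~Khovanskii, \emph{Newton polyhedra and toroidal varieties},
Funct. Anal. Appl. 11 (1977).

\bibitem[Kol]{Kol} J.~Koll\'ar, \emph{Kodaira's canonical bundle formula and
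adjunction}, in: Flips for 3-folds and 4-folds, Oxford Univ. Press, 2007.

\bibitem[LS]{LS} J.~Liu and V.~V.~Shokurov, \emph{Optimal bounds on surfaces},
preprint, 2023.

\bibitem[MM]{MM} Y.~Miyaoka and S.~Mori, \emph{A numerical criterion for
uniruledness}, Ann. of Math. 124 (1986).

\bibitem[Sou]{Sou} K.~Soundararajan, \emph{Approximating 1 from below using $n$
Egyptian fractions}, preprint, 2005.

\bibitem[Tot]{Tot} B.~Totaro, \emph{Klt varieties with conjecturally minimal volume},
arXiv:2210.11354.

\bibitem[UI]{UI} \emph{Uniform indices and effective Iitaka fibrations},
arXiv:2612.25064.

\end{thebibliography}

\end{document}
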